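\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\ii}{\mathrm i}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\St}{\operatorname{St}}
\def\d{\partial}
\def\un{{1\!\! 1}}
\def\r{\mathfrak{r}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Finite-gap solutions]{Finite-gap solutions of the Dubrovin--Zhang hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the finite-gap solutions of the Dubrovin--Zhang hierarchy of an arbitrary semi-simple Frobenius manifold. The spectral curve is a Galois covering of the line whose group is the reflection group of the Frobenius manifold. This group is usually infinite, as for the quantum cohomology of the projective plane, and the curve then has infinite genus. We show that it still has a finite Prym period matrix, and that the corresponding theta function gives a tau-function of the hierarchy.

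The equations are infinite series in the derivatives, and we solve them to all orders of the long wave expansion. In this class, every non-singular solution of the stationary equations is given by our formula. The spaces of coverings are again Frobenius manifolds, and their principal hierarchies contain the Whitham equations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the solutions of the hierarchies that Dubrovin and Zhang~\cite{DZ} attach to semi-simple Frobenius manifolds. We extend to all these hierarchies the basic results of the finite-gap theory of the KdV equation: the Its--Matveev formula, the integration of Novikov's stationary equations, and the diagonal form of the Whitham equations.

The background on Frobenius manifolds can be found in~\cite{Dub96,Dub99}, on the Givental group in~\cite{Giv01,PPZ,Tel}, and on the finite-gap theory in~\cite{DMN,Mum}.

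\subsection{The problem of integration}
The structure of the Dubrovin--Zhang hierarchies is by now well understood. Buryak, Posthuma and Shadrin~\cite{BPS} proved the polynomiality of the equations and of the first bracket, and Liu, Wang and Zhang~\cite{LWZ} that of the second bracket. The hierarchies are equivalent to the double ramification hierarchies~\cite{BLS,BSS}, and in rank one they exhaust the tau-symmetric Hamiltonian hierarchies with non-zero dispersion~\cite{HI}.

Much less is known about their solutions. The quasi-Miura transformation produces the monotone ones. It is singular where a Riemann invariant has a critical point, so it does not apply to periodic waves. For KdV, these waves are described by the theory of Novikov, Dubrovin, Its and Matveev~\cite{Nov,IM,DMN}, which Krichever~\cite{Kri} extended to other Lax equations: the tau-function is a theta function of a compact spectral curve. To our knowledge, such solutions have been found only for those Dubrovin--Zhang hierarchies that were first identified with a classical one, such as the Drinfeld--Sokolov and Toda hierarchies. This leaves out the generic Frobenius manifold, and already the quantum cohomology of $\CP^2$.

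\subsection{Coverings with reflection monodromy}
A semi-simple Frobenius manifold of dimension $s$ has a monodromy group $W$ generated by $s$ reflections, one for each canonical coordinate $u_i$. For the Drinfeld--Sokolov hierarchies $W$ is a Weyl group, and the relevant abelian varieties are the generalized Prym varieties of coverings with group $W$, cf.~\cite{Kan}. The idea that coverings with group $W$ should govern the quasi-periodic solutions in general is not ours; we recall it from Dubrovin's surveys of the subject~\cite{Dub08,Dub09}. The difficulty is that $W$ is usually infinite and preserves no positive form, so the theory of compact Riemann surfaces does not apply.

We replace each $u_i$ by a cluster of $2g_i+1$ branch points, all with the same reflection as monodromy, and put $G=\sum g_i$. The condition on the differentials at infinity is supplied by the Frobenius manifold. Our main result, Theorem~\ref{thm:main}, says that such a covering carries exactly $G$ independent regular Prym differentials, that their period matrix $\Pi^R$ is a Riemann matrix, and that
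\begin{equation*}
\tau=\exp\left(\tfrac12\, t\cdot Q^Rt\right)\theta\left(K^Rt+\zeta\,\middle|\,\Pi^R\right)
\end{equation*}
is a tau-function of the hierarchy. Here $K^R$ and $Q^R$ are given by integrals of the Prym differentials of the second kind. We also prove the following.
\begin{itemize}
\item Every non-singular solution of the stationary equations of the hierarchy has this form (Theorem~\ref{thm:complete}).
\item The $s+2G$ branch points are canonical coordinates on a new Frobenius manifold, and Riemann invariants of the Whitham equations (Theorem~\ref{thm:whitham}). This extends the results of~\cite{FFM,Kri94} and Dubrovin's construction on Hurwitz spaces~\cite{Dub96}.
\item As the Frobenius manifold varies, the matrices $\Pi^R$ fill an open subset of the Siegel half-space (Theorem~\ref{thm:open}). So in general they come neither from Jacobians nor from classical Prym varieties.
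\end{itemize}

Let us say what we mean by a solution. The equations of the hierarchy are formal series in the derivatives, so a small parameter is needed in order to substitute a function into them. We use the size $\sigma$ of the clusters. The theta function is a convergent, holomorphic function of the times and of $\sigma$, and the equations hold as identities of power series in $\sigma$. We make no claim about the convergence of the equations themselves, or about coverings whose branch points are far from the points $u_i$.

\subsection{The Givental group and arbitrary tau-functions}
Our method uses no Lax operator. We start from the deformation of the hierarchy along the Givental group found in~\cite{BPS}, and show that Givental's operator maps \emph{all} tau-functions of $s$ copies of KdV bijectively to the tau-functions of the hierarchy. We then apply this operator to a product of hyperelliptic theta functions, and recognize the result as the solution of a gluing problem for Prym differentials.

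Several ingredients have predecessors. For simple singularities, Givental and Milanov~\cite{Giv03,GM} derived Hirota equations from those of KdV by conjugating vertex operators; the phase factors of these operators were studied by Milanov~\cite{Mil}. Deformations of hierarchies by quadratic operators on tau-functions are also considered in~\cite{LRYZ}. The interpretation of Givental's propagator as the expansion of a Bergman kernel is that of~\cite{DOSS}, and our gluing argument follows the sewing of Riemann surfaces~\cite{Yam}.

\subsection{Organization of the paper}
Section~\ref{sec:transport} deals with the action of the Givental group on arbitrary tau-functions. In Section~\ref{sec:theta} we compute this action on theta functions, for any semi-simple cohomological field theory. In Section~\ref{sec:prym} we introduce the coverings and prove the main theorem. Section~\ref{sec:complete} contains its converse, and Section~\ref{sec:whitham} the Whitham equations. In Section~\ref{sec:open} we discuss which abelian varieties occur.

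\section{The Givental group acts on all tau-functions}\label{sec:transport}

In this section we recall the definition of the hierarchy, fix the class of solutions, and describe all solutions in this class.

\subsection{Semi-simple theories}
Consider a semi-simple cohomological field theory with flat unit on a space $V$ of dimension $s$, with scalar product $\langle\,,\rangle$. We fix an orthonormal basis $e_1,\dots,e_s$ of rescaled idempotents. The unit is $\un=\sum\nu_\alpha e_\alpha$ with all $\nu_\alpha\neq0$. We write $t=\sum t_{\alpha,p}e_\alpha z^p$, denote the pairs $(\alpha,p)$ by capital letters, and put $\d_A=\d/\d t_A$ and $\d_x=\sum\nu_\alpha\d_{\alpha,0}$.

Let $R(z)=1+R_1z+\cdots$ be a matrix series with $R(z)R(-z)^{\top}=1$. We define a symmetric matrix $P=(P_{AB})$ and an operator $\hat R$ by
\begin{gather}
\sum_{p,q\geq0}P_{\alpha,p;\beta,q}\,z^pz'^q=\left(\frac{1-R(z)R(z')^{\top}}{z+z'}\right)_{\alpha\beta},\label{eq:P}\\
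(\hat R\tau)(t)=\Big(e^{\frac12\sum P_{AB}\d_A\d_B}\tau\Big)(Rt).\label{eq:Rhat}
\end{gather}
Here $Rt$ is the product $R(z)t(z)$. Formula~\eqref{eq:P} and the chain rule give $\hat R\circ\hat R'=\widehat{R'R}$.

By the theorem of Givental and Teleman~\cite{Giv01,Tel}, the partition function $Z$ of the theory is obtained, for a suitable $R$ and up to a constant factor, as follows. One takes the product $\prod_\alpha Z_{KdV}(t_\alpha/\nu_\alpha;\hbar/\nu_\alpha^2)$ of Witten--Kontsevich partition functions, shifts $t$ by $z(1-R(z))\un$, and applies~\eqref{eq:Rhat} with $\hbar P$ in place of $P$. Our $R$ is the inverse of the matrix denoted by this letter in~\cite{PPZ}.

Put $w_{\alpha,n}=\hbar\,\d_x^{n+1}\d_{\alpha,0}\log Z$. According to~\cite{BPS},
\begin{equation}\label{eq:Omega}
\hbar\,\d_A\d_B\log Z=\Omega_{AB}(w),\qquad \Omega_{AB}=\sum_{g\geq0}\hbar^g\Omega^{[g]}_{AB},
\end{equation}
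where $\Omega^{[g]}_{AB}$ is a polynomial of differential degree $2g$ in the $w_{\alpha,n}$, $n\geq1$, whose coefficients are power series in the $w_{\alpha,0}$. The string equation gives $w_{\alpha,n}=\delta_{n,1}\nu_\alpha+t_{\alpha,n}+O(t^2)+O(\hbar)$, so~\eqref{eq:Omega} determines the series $\Omega_{AB}$ uniquely. The Dubrovin--Zhang hierarchy is the system $\d_Bw_{\alpha,0}=\d_x\Omega_{\alpha,0;B}$, and its tau-functions are the functions that satisfy~\eqref{eq:Omega} in place of $Z$. Rescaling the times, we set $\hbar=1$.

For $R=1$ the tau-functions are the products $\prod_\alpha\tau_\alpha(t_\alpha)$ of tau-functions of the KdV hierarchy, normalized by $w=\d_0^2\log\tau$ and $\d_1w=w\,\d_0w+\frac1{12}\d_0^3w$.

We use the ancestor times throughout. A calibration changes the times by a triangular substitution and multiplies the tau-functions by the exponential of a quadratic function, so it does not affect the form of our results.

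\subsection{Long waves}
We assign the weight $1+n/2$ to $w_{\alpha,n}$. We shall see in the proof of Theorem~\ref{thm:transport} that $\Omega_{\alpha,p;\beta,q}=\sum_{m\geq0}\Omega^{(m)}_{\alpha,p;\beta,q}$, where the $m$-th term is a polynomial of weight $p+q+1+m$, and $\Omega^{(0)}$ corresponds to $R=1$. In the slow times
\begin{equation*}
T_{\alpha,p}=\sigma^{p+1/2}\,t_{\alpha,p}
\end{equation*}
the equations for $F=\log\tau$ therefore read
\begin{equation}\label{eq:slow}
\frac{\d^2F}{\d T_A\d T_B}=\sum_{m\geq0}\sigma^m\,\Omega^{(m)}_{AB}(w),
\end{equation}
where the $w_{\alpha,n}$ are now formed with the derivatives in $T$. This is the usual scaling for waves of amplitude $\sigma$ and wave number $\sigma^{1/2}$.

\begin{definition}\label{def:tau}
A \emph{tau-function} of the hierarchy is a series $\tau=e^F$ with $F\in\C[[T]][[\sigma]]$ that satisfies~\eqref{eq:slow}. A function that is holomorphic in $\sigma$ and in any finite set of the variables $T$ is called a tau-function if its Taylor series is one.
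\end{definition}

A holomorphic tau-function satisfies~\eqref{eq:slow}, truncated after the term $\sigma^m$, with an error $O(\sigma^{m+1})$. If $\Omega_{AB}$ is a polynomial, it satisfies the corresponding equation exactly.

\subsection{The bijection}

\begin{theorem}\label{thm:transport}
The operator $\hat R$ is a bijection from the set of products of $s$ tau-functions of the KdV hierarchy, with coefficients in $\C[[\sigma]]$, onto the set of tau-functions of the Dubrovin--Zhang hierarchy.
\end{theorem}

\begin{proof}
We work in the variables $T$. In these variables $\hat R$ is the operator~\eqref{eq:Rhat} associated with $R(\sigma z)$. Its matrix $P$ has entries $\sigma^{p+q+1}P_{\alpha,p;\beta,q}$, so $\hat R$ is an invertible operator on $\C[[T]][[\sigma]]$, equal to the identity modulo $\sigma$. We denote the derivatives of $F$ by subscripts.

\emph{Step 1.} Put $\r=\log R(\sigma z)$. The operators associated with $e^{\epsilon\r}$ form a one-parameter group. Apply them to an arbitrary invertible series $\tau$, and let $F\in\C[[T]][\epsilon][[\sigma]]$ be the logarithm of the result. Then
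\begin{equation*}
\d_\epsilon F=\sum_C(\r T)_CF_C+\frac12\sum_{C,D}\dot P_{CD}\left(F_{CD}+F_CF_D\right),
\end{equation*}
where $\dot P$ has the generating function $-(\r(z)+\r(z')^{\top})/(z+z')$. Consider the derivation
\begin{equation*}
X=\sum_C\Big((\r T)_C+\sum_D\dot P_{CD}F_D\Big)\d_C,
\end{equation*}
which is divisible by $\sigma$. Differentiating $n\geq2$ times, we obtain
\begin{equation}\label{eq:H}
(\d_\epsilon-X)F_{A_1\dots A_n}=H_{A_1\dots A_n}.
\end{equation}
Here $H_{A_1\dots A_n}$ is a universal expression with constant coefficients in the derivatives of $F$ \emph{of order at least two}. It is divisible by $\sigma$, and it is a polynomial modulo each power of $\sigma$. In particular, $(\d_\epsilon-X)w_{\alpha,n}$ is an expression of the same kind, which we denote by $H_{\alpha,n}$.

\emph{Step 2.} Let $\cA=\C[w_{\alpha,n}]$. To any collection $\Omega=(\Omega_{AB})$ of elements of $\cA[\epsilon][[\sigma]]$ we associate the derivations
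\begin{equation*}
D_C=\sum_{\alpha,n}\left(\d_x^{n+1}\Omega_{\alpha,0;C}\right)\frac{\d}{\d w_{\alpha,n}}.
\end{equation*}
Fix an ordering of every multi-index. Let $\Phi_{AB}(\Omega)$ be obtained from
\begin{equation}\label{eq:prePhi}
H_{AB}-\sum_{\alpha,n}\frac{\d\Omega_{AB}}{\d w_{\alpha,n}}H_{\alpha,n}
\end{equation}
by replacing each $F_{A_1\dots A_n}$ in the expressions $H$ by $D_{A_n}\cdots D_{A_3}\Omega_{A_1A_2}$. The class of $\Phi(\Omega)$ modulo $\sigma^{m+1}$ depends only on $\Omega$ modulo $\sigma^m$. Hence the equation
\begin{equation}\label{eq:ODE}
\d_\epsilon\Omega=\Phi(\Omega)
\end{equation}
has a unique solution that starts at $\epsilon=0$ from the collection $\Omega^{(0)}$ of $s$ copies of KdV. This is the deformation equation of~\cite{BPS}. All our formulas are homogeneous if $\sigma$ has weight $-1$ and $\d_{\alpha,p}$ has weight $p+1/2$. So the coefficient of $\sigma^m$ in $\Omega_{\alpha,p;\beta,q}$ has weight $p+q+1+m$. In particular, all its monomials have even differential degree.

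\emph{Step 3.} Put $\Delta_{AB}=F_{AB}-\Omega_{AB}(w)$, and let $J$ be the $\sigma$-adically closed ideal generated by the $\Delta_{AB}$ and their derivatives in $T$. For any $f\in\cA[\epsilon][[\sigma]]$ we have $\d_C(f(w))\equiv(D_Cf)(w)$ modulo $J$. Therefore $F_{A_1\dots A_n}$ is congruent to $(D_{A_n}\cdots D_{A_3}\Omega_{A_1A_2})(w)$.

By~\eqref{eq:H} and the chain rule, $(\d_\epsilon-X)\Delta_{AB}$ is the expression~\eqref{eq:prePhi} minus $(\d_\epsilon\Omega_{AB})(w)$. By~\eqref{eq:ODE} it lies in $\sigma J$. So does $X\Delta_{AB}$, and we conclude that
\begin{equation*}
\d_\epsilon\Delta_{AB}\in\sigma J.
\end{equation*}
Suppose that all $\Delta_{AB}$ vanish for one value of $\epsilon$. If they are divisible by $\sigma^m$ for all $\epsilon$, then they are constant in $\epsilon$ modulo $\sigma^{m+1}$, and hence divisible by $\sigma^{m+1}$. So they vanish identically. Thus $\tau$ is a product of KdV tau-functions if and only if $\log\hat R\tau$ satisfies $F_{AB}=\Omega_{AB}|_{\epsilon=1}(w)$.

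\emph{Step 4.} It remains to identify $\Omega|_{\epsilon=1}$ with the right hand side of~\eqref{eq:slow}. Let $Z_\sigma$ be the partition function of the theory with the matrix $R(\sigma z)$. By the Witten--Kontsevich theorem, $Z_{KdV}(cT;c^2)$ is a KdV tau-function for every number $c\neq0$, and so are its translates. Hence Step~3 applies to $Z_\sigma(\sqrt\hbar\,T;\hbar)$ for every number $\hbar\neq0$. It gives
\begin{equation*}
\hbar\,\d_A\d_B\log Z_\sigma=\Omega_{AB}|_{\epsilon=1}\big(\hbar^{n/2}w_{\alpha,n}\big),\qquad w_{\alpha,n}=\hbar\,\d_x^{n+1}\d_{\alpha,0}\log Z_\sigma.
\end{equation*}
In a monomial $\hbar^{g-1}\sigma^m\prod_{j=1}^nt_{\alpha_j,p_j}$ of $\log Z_\sigma$ we have $m+\sum p_j=3g-3+n$. So this is an identity of power series in $t$ and $\hbar$ with polynomial coefficients in $\sigma$, and we may put $\sigma=1$. The uniqueness in~\eqref{eq:Omega} and the homogeneity found in Step~2 complete the proof.
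\end{proof}

\section{Theta functions}\label{sec:theta}

In this section we apply Theorem~\ref{thm:transport} to the finite-gap solutions of KdV.

\subsection{The hyperelliptic data}
Fix numbers $u_1,\dots,u_s$; their values will matter only in the next section. For each $i$, choose $g_i\geq0$ and distinct numbers $c_{i,0},\dots,c_{i,2g_i}$. Let $C_i$ be the curve
\begin{equation*}
y^2=\prod_{j=0}^{2g_i}2(\lambda-\lambda_{i,j}),\qquad\lambda_{i,j}=u_i+\sigma c_{i,j}.
\end{equation*}
Near its point at infinity we use the coordinate $k=k_i=\sqrt{2(\lambda-u_i)}$, with $y\sim k^{2g_i+1}$. We choose a symplectic basis of cycles $\mathfrak a_n,\mathfrak b_n$ for $\sigma=1$ and transport it by rescaling $k$.

Define the functions $m_p(k)$, $p\in\Z$, by $m_p=k^{2p-1}/(2p-1)!!$ for $p\geq0$ and by $\d_\lambda m_p=m_{p-1}$. For $p\geq0$ put
\begin{equation*}
\phi_p^+=m_p\,d\lambda=\frac{k^{2p}\,dk}{(2p-1)!!},\qquad
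\phi_p^-=(-1)^{p+1}m_{-p-1}\,d\lambda=\frac{(2p+1)!!\,dk}{k^{2p+2}}.
\end{equation*}
Let $\varpi_n$ be the normalized holomorphic differentials on $C_i$, and $\Pi$ their period matrix. Let $\eta_q$ be the differential of the second kind with zero $\mathfrak a$-periods and with principal part $\phi^+_q$ at infinity. All of them are odd under the hyperelliptic involution, and we have
\begin{equation}\label{eq:QK}
\eta_q=\phi_q^++\sum_pQ_{pq}\phi_p^-,\qquad\varpi_n=\sum_pK_{np}\phi_p^-,\qquad\oint_{\mathfrak b_n}\eta_p=2\pi\ii K_{np},
\end{equation}
with a symmetric matrix $Q$. From now on $Q$, $K$ and $\Pi$ denote the direct sums of these matrices over $i=1,\dots,s$. Thus $\Pi$ has size $G=\sum g_i$.

The Its--Matveev formula, in the form given in~\cite[\S3.1]{Dub18}, says that
\begin{equation}\label{eq:IM}
\exp\left(\tfrac12\,t\cdot Qt\right)\theta(Kt+\zeta\,|\,\Pi),\qquad
\theta(\zeta\,|\,\Pi)=\sum_{n\in\Z^G}e^{\pi\ii\,n\cdot\Pi n+2\pi\ii\,n\cdot\zeta},
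\end{equation}
is a product of $s$ tau-functions of KdV. We assume that $\theta(\zeta|\Pi)\neq0$. The matrix $\Pi$ does not depend on $\sigma$, while $Q_{pq}$ and $K_{np}$ are proportional to $\sigma^{p+q+1}$ and $\sigma^{p+1/2}$. So~\eqref{eq:IM} is a function of the slow times alone.

\subsection{The deformed data}
We regard $R$ as the infinite matrix of multiplication by $R(z)$, and define
\begin{equation}\label{eq:deformed}
\begin{aligned}
Q^R&=R^{\top}Q(1-PQ)^{-1}R,\\
K^R&=K(1-PQ)^{-1}R,\\
\Pi^R&=\Pi+2\pi\ii\,K(1-PQ)^{-1}PK^{\top}.
\end{aligned}
\end{equation}
Expanding the inverses, we see that $\sigma^{-p-q-1}Q^R_{\alpha,p;\beta,q}$, $\sigma^{-p-1/2}K^R_{n;\alpha,p}$ and $\Pi^R$ are well-defined power series in $\sigma$.

\begin{theorem}\label{thm:theta}
For any semi-simple cohomological field theory,
\begin{equation}\label{eq:main}
\tau=\exp\left(\tfrac12\,t\cdot Q^Rt\right)\theta\left(K^Rt+\zeta\,\middle|\,\Pi^R\right)
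\end{equation}
is a tau-function of the Dubrovin--Zhang hierarchy. If $|R_\ell|\leq C^\ell\ell!$ for some $C$, then all the series~\eqref{eq:deformed} converge in a common disc around $\sigma=0$, locally uniformly in the $c_{i,j}$, and $\operatorname{Im}\Pi^R>0$ in this disc.
\end{theorem}

\begin{proof}
The operator $\exp(\frac12\sum P_{AB}\d_A\d_B)$ maps $\exp(\frac12t\cdot Qt+b\cdot t)$ to
\begin{equation*}
\det(1-PQ)^{-1/2}\exp\left(\tfrac12\,t\cdot QSt+b\cdot St+\tfrac12\,b\cdot SPb\right),\qquad S=(1-PQ)^{-1}.
\end{equation*}
This is the usual Gaussian formula; modulo any power of $\sigma$ only finitely many entries of $P$ are involved. We apply it to each term of~\eqref{eq:IM}, with $b=2\pi\ii K^{\top}n$. This is allowed because at each order in $\sigma$ we only differentiate the theta series finitely many times. After the substitution $t\mapsto Rt$ we get~\eqref{eq:main}, up to a constant factor. The first statement now follows from Theorem~\ref{thm:transport}.

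Suppose that $|R_\ell|\leq C^\ell\ell!$. By~\eqref{eq:P}, the block $P_{pq}$ is an alternating sum of $q+1$ products $R_aR_b^{\top}$ with $a+b=p+q+1$. After increasing $C$, we get $|P_{pq}|\leq C^{p+q+1}p!\,q!$. The numbers $(2p+1)!!(2q+1)!!\,Q_{pq}$ are Taylor coefficients at infinity of the regular part of the fundamental bidifferential of $C_i$. So there is a constant $C'$ such that
\begin{equation*}
|Q_{pq}|\leq\frac{(C'|\sigma|)^{p+q+1}}{(2p+1)!!\,(2q+1)!!},\qquad
|K_{np}|\leq\frac{(C'|\sigma|)^{p+1/2}}{(2p+1)!!}.
\end{equation*}

Fix $r>0$ with $Cr^2<1$. Let $\cH_\pm$ be the Hilbert space of sequences $(f_{i,p})$ for which the forms $\sum_pf_{i,p}\phi_p^\pm$ are square integrable on the circles $|k_i|=r$. In the orthonormal bases proportional to the $\phi^\pm_p$, the entries of the operators
\begin{equation*}
P\colon\cH_-\to\cH_+\qquad\text{and}\qquad Q\colon\cH_+\to\cH_-
\end{equation*}
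are bounded by $(Cr^2)^{p+q+1}$ and by $(C'|\sigma|/r^2)^{p+q+1}$, respectively. Thus $P$ is bounded and $\|Q\|=O(\sigma)$. The columns of $R$ lie in $\cH_+$, those of $K^{\top}$ lie in $\cH_-$, and the pairing $\sum f^+_Af^-_A$ between these spaces is bounded. Hence the Neumann series in~\eqref{eq:deformed} converge for small $\sigma$. Finally, $\Pi^R=\Pi+O(\sigma)$.
\end{proof}

\section{Prym differentials}\label{sec:prym}

In this section we show that for a Frobenius manifold the matrices~\eqref{eq:deformed} are the periods of differentials on a global spectral curve.

\subsection{The reflection group}
Consider a conformal Frobenius manifold of conformal dimension $d$, at a point with distinct canonical coordinates $u_1,\dots,u_s$. Let $U=\operatorname{diag}(u_1,\dots,u_s)$, and let $\mu$ be the grading operator. It is skew-symmetric, and $\mu\un=-\frac d2\un$. The hierarchy of the Frobenius manifold, expanded at this point, is the hierarchy of the unique matrix $R$ with
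\begin{equation}\label{eq:Rrec}
[U,R_{\ell+1}]=R_\ell(\mu-\ell),\qquad\ell\geq0,
\end{equation}
see~\cite{DZ,BPS,Tel}. The periods of the Frobenius manifold are the solutions of the Fuchsian system
\begin{equation}\label{eq:Fuchs}
(U-\lambda)\,\d_\lambda I^{(0)}=\left(\mu+\tfrac12\right)I^{(0)}.
\end{equation}
Let $\cE$ be the local system on $\C\setminus\{u_1,\dots,u_s\}$ whose sections are the sequences $I=(I^{(n)})_{n\in\Z}$ of $V$-valued functions such that $\d_\lambda I^{(n)}=I^{(n+1)}$ and $I^{(0)}$ satisfies~\eqref{eq:Fuchs}. We allow arbitrary constants of integration, so that no non-resonance condition will be needed. The form
\begin{equation*}
(I\,|\,\tilde I)=4\,\big\langle(\lambda-U)I^{(0)},\tilde I^{(0)}\big\rangle
\end{equation*}
does not depend on $\lambda$.

Comparing the coefficients, we see that~\eqref{eq:Rrec} is equivalent to the statement that the series
\begin{equation}\label{eq:root}
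\beta_i^{(n)}=\sum_{\ell\geq0}R_\ell^{\top}e_i\;m_{\ell-n}(k_i)
\end{equation}
satisfies~\eqref{eq:Fuchs} for $n=0$ and every $i$. A formal solution at a Fuchsian point converges. So $\beta_i$ is a section of $\cE$, and $|R_\ell|\leq C^\ell\ell!$. We call $\beta_i$ a \emph{root}. It is odd in $k_i$, and $(\beta_i|\beta_i)=2$.

The residue of~\eqref{eq:Fuchs} at $u_i$ has rank one and trace $-1/2$. Hence there is a fundamental matrix of the form
\begin{equation}\label{eq:fund}
\Gamma_i(\lambda)\operatorname{diag}(k_i^{-1},1,\dots,1)
\end{equation}
with first column $\beta_i^{(0)}$, where $\Gamma_i$ is holomorphic and invertible near $u_i$. The sections of $\cE$ that are holomorphic at $u_i$ form the hyperplane $\beta_i^\perp$, and the monodromy around $u_i$ is the reflection $I\mapsto I-(I|\beta_i)\beta_i$.

We denote by $W$ the monodromy group of $\cE$. Its action on the solutions of~\eqref{eq:Fuchs} is Dubrovin's reflection group, and the Gram matrix of a distinguished system of roots is the symmetrized Stokes matrix~\cite{Dub99}.

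\subsection{The spectral curve}
We take the radius $r$ of the previous section so small that the discs $D_i=\{|k_i|<r\}$ in the $\lambda$-plane have disjoint closures. For small $\sigma\neq0$ the points $\lambda_{i,j}$ lie in $D_i$.

On the boundary of $D_i$, the system $\cE$ is the direct sum of the constant system $\beta_i^\perp$ and of the sign system $\C\beta_i$. Since the number of branch points in $D_i$ is odd, the second summand is the restriction of the sign system of the double covering $C_i$. We can therefore extend $\cE$ from the exterior of the discs to a new local system $\cL$ on $\C\setminus\{\lambda_{i,j}\}$. Over $D_i$ it is the sum of $\beta_i^\perp$ and of the sign system of $C_i$.

The monodromy group of $\cL$ is again $W$. The \emph{spectral curve} $\Sigma\to\C$ is the corresponding Galois covering with group $W$. It is branched over $N=s+2G$ points, with a reflection as the monodromy at each of them. If $W$ is infinite and $G>0$, then $\Sigma$ has infinite genus.

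\begin{definition}
A \emph{Prym differential} is a linear map of sheaves $I\mapsto\omega(I)$ from $\cL$ to holomorphic $1$-forms such that near each branch point $\lambda_{i,j}$ all forms $\omega(I)$ are holomorphic in $\sqrt{\lambda-\lambda_{i,j}}$. We say that $\omega$ has \emph{principal part} $t\in V[z]$ if for large $\lambda$
\begin{equation}\label{eq:principal}
\omega(I)=\Big(\sum_{\alpha,p}t_{\alpha,p}\langle I^{(-p)},e_\alpha\rangle+\langle I^{(0)},\chi(\lambda)\rangle\Big)d\lambda,
\end{equation}
where $\chi$ is a single-valued holomorphic function with $\chi(\infty)=0$. We call $\omega$ \emph{regular} if it has principal part $0$.
\end{definition}

In other words, a Prym differential is a $W$-equivariant holomorphic form on $\Sigma$ with values in the dual of the fibre of $\cL$. Over $D_i$ it consists of the holomorphic forms $\omega(I)$, $I\in\beta_i^\perp$, on the disc, and of an odd holomorphic form $\omega(\beta_i)$ on the part of $C_i$ lying over the disc. We choose the cycles $\mathfrak a_n,\mathfrak b_n$ in these parts of the curves. The integrals of the forms $\omega(\beta_i)$ over them are the $\mathfrak a$- and $\mathfrak b$-\emph{periods} of $\omega$.

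\begin{remark}
For the orbit space of a finite Coxeter group, the eigenvalues of $\mu$ lie in $(-\frac12,\frac12)$. A fundamental matrix at infinity is then $(1+O(\lambda^{-1}))\lambda^{-\mu-1/2}$, so $\omega$ is regular exactly when it is holomorphic on the compactification of $\Sigma$. In general, regularity is not a condition of boundedness: for $\CP^2$ the coefficient of a regular differential may decay only like $\lambda^{-1/2}$.
\end{remark}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Consider any semi-simple conformal Frobenius manifold at a point with distinct canonical coordinates, any genera $g_i$ and any configuration $c_{i,j}$. Let $\sigma\neq0$ be sufficiently small.
\begin{enumerate}
\item For every $t\in V[z]$ and $a\in\C^G$ there is a unique Prym differential $\omega$ with principal part $t$ and $\mathfrak a$-periods $a$.
\item The vector of $\mathfrak b$-periods of $\omega$ is $\Pi^Ra+2\pi\ii K^Rt$, and
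\begin{equation}\label{eq:Qperiod}
\frac1{2\pi\ii}\sum_{i=1}^s\oint_{|k_i|=r}\langle\beta_i^{(-p-1)},e_\alpha\rangle\,\omega(\beta_i)=\big(Q^Rt+(K^R)^{\top}a\big)_{\alpha,p}.
\end{equation}
\item The period matrix $\Pi^R$ of the regular Prym differentials is symmetric and has positive imaginary part. The function~\eqref{eq:main} built from these periods is a tau-function of the Dubrovin--Zhang hierarchy.
\end{enumerate}
\end{theorem}

We prove the theorem by matching the interior and the exterior of the discs. A collection of odd holomorphic forms defined near the circles $|k_i|=r$ can be written as $\sum_p(f^+_{i,p}\phi_p^++f^-_{i,p}\phi_p^-)$. We call $f^\pm\in\cH_\pm$ its \emph{boundary values}.

\begin{lemma}\label{lem:in}
These forms extend holomorphically to the parts of the curves $C_i$ over the discs, with $\mathfrak a$-periods $a$, if and only if
\begin{equation}\label{eq:in}
f^-=Qf^++K^{\top}a.
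\end{equation}
The extension is $\sum f^+_A\eta_A+\sum a_n\varpi_n$, and its $\mathfrak b$-periods are $2\pi\ii Kf^++\Pi a$.
\end{lemma}

\begin{proof}
The series $\sum_pf^+_{i,p}\eta_p$ converges over the closed disc. Indeed, it is the Cauchy integral of $\sum_pf^+_{i,p}m_{p+1}$ against the fundamental bidifferential along a slightly larger circle. If an extension exists, subtract this series from it. The difference has $f^+=0$, so it continues holomorphically to the point at infinity of $C_i$. Hence it equals $\sum a_n\varpi_n$. All the statements now follow from~\eqref{eq:QK}.
\end{proof}

By an \emph{exterior differential} we mean a linear map $\omega$ from $\cE$ to holomorphic $1$-forms, defined on a neighbourhood of $\C\setminus\bigcup D_i$, such that $\omega(I)$ extends holomorphically to $D_i$ for all $I\in\beta_i^\perp$. Its boundary values are those of the forms $\omega(\beta_i)$.

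\begin{lemma}\label{lem:out}
Let $t\in V[z]$, and let $f^-\in\cH_-$ be holomorphic near the circles. There is a unique exterior differential with principal part $t$ and boundary value $f^-$. Its other boundary value is
\begin{equation}\label{eq:out}
f^+=Rt+Pf^-.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $t=0$. The fundamental matrix of~\eqref{eq:Fuchs} is invertible away from the points $u_i$. So $\omega(I)=\langle I^{(0)},\chi\rangle d\lambda$ on the whole exterior domain, with a single-valued $\chi$. By~\eqref{eq:fund}, the first component of $\Gamma_i^{\top}\chi$ is $\omega(\beta_i)/dk_i$, and $\omega$ is an exterior differential if and only if the other components extend holomorphically to $D_i$.

If $f^-=0$, the first component extends as well. Then $\chi$ is entire and vanishes at infinity, so $\chi=0$. This proves the uniqueness. For the existence, write $\sum_pf^-_{i,p}\phi_p^-=h_i\,dk_i$. Let $\chi$ be the sum over $i$ of the negative parts of the Laurent series of $(\Gamma_i^{\top})^{-1}(h_i,0,\dots,0)^{\top}$ in $\lambda-u_i$. Then $\Gamma_i^{\top}\chi-(h_i,0,\dots,0)^{\top}$ is holomorphic in $D_i$, as required. This formula also shows that the map $f^-\mapsto f^+$ is bounded in the norms of $\cH_\pm$. Since $P$ is bounded, it is enough to check~\eqref{eq:out} for finite sums $f^-$.

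Let us identify $m_p(k_i)\,d\lambda$ with $e_iz^p$ for all $p\in\Z$. Then $f^-$ becomes $f(z)=\sum_qf^-_q(-z)^{-1-q}$. By~\eqref{eq:root}, the exterior differential $\langle I^{(n)},v\rangle d\lambda$, $v\in V$, has boundary values
\begin{equation}\label{eq:bv}
f^++f^-=R(z)z^{-n}v.
\end{equation}
For $n\geq1$ this differential has principal part $0$, by~\eqref{eq:Fuchs}. Hence $R\,(R^{-1}f)_-$ is the boundary value of an exterior differential with principal part $0$; here the subscript denotes the part with negative powers of $z$. The negative part of $R\,(R^{-1}f)_-$ is $f$. So $f^+=R\,(R^{-1}f)_--f$.

On the other hand, for any Laurent series $h$ we have
\begin{equation*}
\operatorname*{Res}_{z'=0}\frac{h(-z')\,dz'}{z+z'}=-h(z)_-,
\end{equation*}
if the denominator is expanded in $z'/z$. Since $R(z')^{\top}=R(-z')^{-1}$, we get
\begin{equation*}
Pf^-=\operatorname*{Res}_{z'=0}\frac{1-R(z)R(z')^{\top}}{z+z'}f(-z')\,dz'=-f+R\,(R^{-1}f)_-.
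\end{equation*}
This proves the lemma for $t=0$. In general we add the first sum in~\eqref{eq:principal}. By~\eqref{eq:bv}, it has $f^-=0$ and $f^+=Rt$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A Prym differential is the same as an exterior differential for which the forms $\omega(\beta_i)$ extend to the curves $C_i$ over the discs. So we have to solve~\eqref{eq:in} and~\eqref{eq:out} simultaneously. Since $\|PQ\|<1$ for small $\sigma$, there is exactly one solution in $\cH_+\oplus\cH_-$:
\begin{equation*}
f^+=(1-PQ)^{-1}(Rt+PK^{\top}a),\qquad f^-=(1-QP)^{-1}(QRt+K^{\top}a).
\end{equation*}
By~\eqref{eq:in} and the estimates for $Q$ and $K$, the series $f^-$ converges outside smaller circles, so both lemmas apply. This proves the first statement.

The $\mathfrak b$-periods are $2\pi\ii Kf^++\Pi a=\Pi^Ra+2\pi\ii K^Rt$. Next, the residue of $m_{q+1}\phi^-_p$ is $\delta_{pq}$, and that of $m_{q+1}\phi^+_p$ is zero. So by~\eqref{eq:root} the left hand side of~\eqref{eq:Qperiod} is $(R^{\top}f^-)_{\alpha,p}$, which proves the second statement. The matrix $\Pi^R$ is symmetric because $P$ and $Q$ are. The rest follows from Theorem~\ref{thm:theta}.
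\end{proof}

\begin{example}[Solitons]
We can also apply Theorem~\ref{thm:transport} to the soliton tau-functions of KdV. Choose indices $i_1,\dots,i_n$, generic values $\kappa_j$ of the coordinates $k_{i_j}$ proportional to $\sigma^{1/2}$, and generic constants $b_j$. The Gaussian formula with $Q=0$ gives the tau-function
\begin{equation*}
\sum_{J\subset\{1,\dots,n\}}\ \prod_{j\in J}b_j\exp\Big(2\sum_{\alpha,p}t_{\alpha,p}\big\langle\beta_{i_j}^{(-p-1)}(\kappa_j),e_\alpha\big\rangle\Big)\prod_{j<l\in J}A_{jl},
\end{equation*}
where
\begin{equation*}
A_{jl}=\left(\frac{\kappa_j-\kappa_l}{\kappa_j+\kappa_l}\right)^{2\delta_{i_j,i_l}}\exp\Big(4\sum_{p,q}P_{i_j,p;i_l,q}\,m_{p+1}(\kappa_j)\,m_{q+1}(\kappa_l)\Big).
\end{equation*}
So every Dubrovin--Zhang hierarchy has $n$-soliton solutions with factorized scattering, and their dispersion law is given by the periods.
\end{example}

\begin{example}[Projective spaces]
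Take the small quantum cohomology at $q=1$. For $\CP^1$ we have $u_{1,2}=\pm2$. Put $\lambda=2\cosh\vartheta$. The wave number of a soliton is $2\langle\beta_1^{(-1)},\un\rangle=2\vartheta$, and its frequency along the class of a point is $2\sinh\vartheta$. This is the dispersion law of the Toda lattice.

For $\CP^2$, equation~\eqref{eq:Fuchs} shows that the wave number is annihilated by the hypergeometric operator $(\lambda\d_\lambda+\frac12)^3-27\d_\lambda^3$. There is a distinguished system of roots with $(\beta_i|\beta_j)=\pm3$ for $i\neq j$~\cite{Dub99}, so $W$ is infinite. Theorem~\ref{thm:main} gives $G$-phase solutions of this hierarchy for every $G$, depending on $2G+3$ branch points and $G$ phases.
\end{example}

\section{The stationary equations}\label{sec:complete}

Novikov~\cite{Nov} defines the finite-gap solutions as the stationary points of linear combinations of the flows. In this section we show that this definition leads to the same solutions.

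We work in the slow times. Let $\cT=V[z][[\sigma]]$, and for $v\in\cT$ put $\d_v=\sum v_A\,\d/\d T_A$. For a tau-function $\tau$, let
\begin{equation*}
\St(\tau)=\{v\in\cT:\ \d_vw_{\alpha,0}=0\text{ for all }\alpha\},
\end{equation*}
and let $\overline{\St}(\tau)\subset V[z]$ be the reduction of this module modulo $\sigma$.

\begin{definition}
The \emph{genus} of $\tau$ is the codimension of $\overline{\St}(\tau)$ in $V[z]$. A tau-function of finite genus $G$ is \emph{non-singular} if the KdV solutions given by its leading term $\tau|_{\sigma=0}$ have smooth spectral curves of total genus $G$.
\end{definition}

If $v_1,\dots,v_G$ span a complement of $\overline{\St}(\tau)$, then successive approximation in $\sigma$ gives
\begin{equation}\label{eq:span}
\cT=\St(\tau)+\sum_{n=1}^G\C[[\sigma]]\,v_n.
\end{equation}
So the genus is the number of independent flows on the solution.

\begin{proposition}\label{prop:genus}
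For a product $\tau$ of KdV tau-functions we have $\overline{\St}(\hat R\tau)=\overline{\St}(\tau)$. In particular, the bijection of Theorem~\ref{thm:transport} preserves the genus.
\end{proposition}

\begin{proof}
If $v\in\St(\tau)$, then $\d_v$ annihilates all second derivatives of $\log\tau$, by~\eqref{eq:slow}. Hence $v\in\St(\tau)$ if and only if
\begin{equation*}
(\d_v-\ell\cdot T-c)\,\tau=0
\end{equation*}
for some $\ell_A,c\in\C[[\sigma]]$. Conjugation by $\hat R$ turns this into an equation of the same form for $\hat R\tau$, with $v$ replaced by $R^{-1}(v-P\ell)$. Here $R$ and $P$ are those of $R(\sigma z)$, so the new vector lies in $\cT$ and is congruent to $v$ modulo $\sigma$. The same argument applies to $\hat R^{-1}$.
\end{proof}

\begin{theorem}\label{thm:complete}
For any semi-simple cohomological field theory, the non-singular tau-functions of genus $G$ are exactly the functions~\eqref{eq:main} with $\sum g_i=G$, up to the exponential of an affine function of the times. Here the parameters $c_{i,j}$ and $\zeta$ are allowed to be power series in $\sigma$, whose constant terms satisfy the conditions of Section~\ref{sec:theta}.
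\end{theorem}

\begin{proof}
We use the following classical facts about a KdV solution $w$ with a smooth curve of genus $g$, see~\cite{DMN,Mum}. The solution determines the branch points and the point $\zeta$ of the Jacobian. Therefore its stationary flows form the kernel of $K$. The first $g$ columns of $K$ are independent, so $w$ satisfies a unique equation
\begin{equation}\label{eq:Novikov}
\d_gw=\sum_{p<g}b_p\,\d_pw.
\end{equation}
By the equations of the hierarchy, this is an ordinary differential equation of order $2g+1$, solved for the highest derivative. So its solutions are determined by the $3g+1$ numbers $b_0,\dots,b_{g-1}$, $w(0),\dots,\d_0^{2g}w(0)$. The map that sends the branch points and $\zeta$ to these numbers is holomorphic and locally injective, and both spaces have dimension $3g+1$. Hence it is a local biholomorphism.

Now let $\hat R\tau$ be non-singular of genus $G$, where $\tau=\prod\tau_i$, and let $g_i$ be the genera of the curves of its leading term. By Proposition~\ref{prop:genus}, the space $\overline{\St}(\tau)$ has codimension $G$. It is contained in the space of stationary flows of $\tau|_{\sigma=0}$, which has the same codimension. So the two spaces coincide, and~\eqref{eq:span} holds for $\tau$ with the vectors $e_iz^p$, $p<g_i$. Since $\tau_i$ depends only on the $i$-th group of times, the corresponding KdV solution satisfies~\eqref{eq:Novikov} with $g=g_i$ and $b_p\in\C[[\sigma]]$.

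A formal arc lifts through a local biholomorphism. Therefore $\tau$ is the function~\eqref{eq:IM} with parameters in $\C[[\sigma]]$, multiplied by $\exp(b\cdot T+c)$. By the Gaussian formula, the last factor only shifts $\zeta$ in $\hat R\tau$ by $O(\sigma)$ and multiplies the result by a factor of the same kind. So $\hat R\tau$ has the required form.

Conversely, let $\tau$ be the function~\eqref{eq:IM} with parameters in $\C[[\sigma]]$. Then $\St(\tau)$ contains the kernel of the surjective map $K\colon\cT\to\C[[\sigma]]^G$, and $\overline{\St}(\tau)$ is contained in the kernel of its reduction. So $\tau$ has genus $G$, and Proposition~\ref{prop:genus} completes the proof.
\end{proof}

\section{The Whitham equations}\label{sec:whitham}

In this section we return to a conformal Frobenius manifold and let the branch points move. We number them as $\lambda_1,\dots,\lambda_N$ and write $\d_j=\d/\d\lambda_j$. The points $u_i$ remain fixed, and the clusters are assumed to be small.

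\subsection{Variational formulas}
We combine the data into the symmetric matrices
\begin{equation*}
M=\begin{pmatrix}Q&K^{\top}\\K&\Pi/2\pi\ii\end{pmatrix},\qquad
M^R=\begin{pmatrix}Q^R&(K^R)^{\top}\\K^R&\Pi^R/2\pi\ii\end{pmatrix}.
\end{equation*}
If we extend $P$ by zero and $R$ by the identity to the second block, then~\eqref{eq:deformed} becomes $M^R=R^{\top}M(1-PM)^{-1}R$.

For $\lambda_j\in D_i$ we use the coordinate $\xi_j=\sqrt{2(\lambda-\lambda_j)}$ on $C_i$. Let $\omega$ be the Prym differential with the data $(t,a)$. The value of $\omega(\beta_i)/d\xi_j$ at $\xi_j=0$ is a linear function of $(t,a)$, and we denote by $\psi_j$ the vector of its coefficients.

\begin{proposition}\label{prop:rauch}
The vectors $\psi_1,\dots,\psi_N$ are linearly independent. There are functions $\gamma_{jl}=\gamma_{lj}$ such that, for distinct $j,l,n$,
\begin{equation}\label{eq:rauch}
\d_jM^R=\psi_j\psi_j^{\top},\qquad\d_l\psi_j=\gamma_{jl}\psi_l,\qquad\d_n\gamma_{jl}=\gamma_{jn}\gamma_{nl}.
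\end{equation}
\end{proposition}

\begin{proof}
Let $\psi_j^0$ be the vector of the values of $\eta_A/d\xi_j$ and $\varpi_n/d\xi_j$ at $\xi_j=0$. The classical Rauch formulas, see~\cite{KK}, say that $\d_jM=\psi_j^0(\psi_j^0)^{\top}$ and $\d_l\psi_j^0=\gamma^0_{jl}\psi_l^0$. Here $\gamma^0_{jl}$ is the value of the fundamental bidifferential at the two ramification points if they lie on the same curve $C_i$, and zero otherwise.

Lemma~\ref{lem:in} and the formula for $f^+$ give $\psi_j=R^{\top}(1-MP)^{-1}\psi_j^0$. Differentiating this expression and the one for $M^R$, we obtain the first two equations, with
\begin{equation*}
\gamma_{jl}=\gamma_{jl}^0+(\psi_l^0)^{\top}P(1-MP)^{-1}\psi_j^0.
\end{equation*}
This function is symmetric in $j$ and $l$.

On $C_i$ the differentials $\varpi_n$ and $\eta_0,\dots,\eta_{g_i}$ span the forms $\lambda^m d\lambda/y$, $0\leq m\leq2g_i$. So the corresponding $N\times N$ minor of the vectors $\psi_j^0$ is, up to a non-zero factor, a product of Vandermonde determinants. The components of $\psi^0_j$ are proportional to $\sigma^p$ and to $\sigma^{-1/2}$. After we divide by these powers, $\psi_j$ differs from $\psi_j^0$ by $O(\sigma)$. This proves the independence. The third equation is now the coefficient of $\psi_l$ in the identity $\d_n\d_l\psi_j=\d_l\d_n\psi_j$.
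\end{proof}

\subsection{Averaging}
On the solution~\eqref{eq:main}, the density $\Omega_{AB}$ is the sum of $Q^R_{AB}$ and a second derivative of $\log\theta$. So its mean value is $Q^R_{AB}$ on any torus $\zeta+\mathbb R^G/\Z^G$ that avoids the theta divisor. The \emph{Whitham equations} describe the slow modulation of the branch points. They consist of the averaged conservation laws and of the conservation of waves:
\begin{equation}\label{eq:whitham}
\d_AQ^R_{\un,0;B}=\d_xQ^R_{AB},\qquad\d_AK^R_{n;\un,0}=\d_xK^R_{nA}.
\end{equation}
Here an index $\un$ means the contraction with the unit, and the $\lambda_j$ are now functions of the times. We put $h_j=\psi_{j;\un,0}$. For small $\sigma$ these functions do not vanish if, for example, the $c_{i,j}$ are real and the $\mathfrak a$-cycles surround the gaps, since the zeros of $\eta_0$ then lie inside the gaps.

\begin{theorem}\label{thm:whitham}
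On the set where all $h_j\neq0$, the metric $\sum_jh_j^2\,d\lambda_j^2$ defines a semi-simple Frobenius manifold of dimension $s+2G$, with canonical coordinates $\lambda_j$ and the same conformal dimension $d$. The Whitham equations are equivalent to
\begin{equation}\label{eq:diag}
\d_A\lambda_j=\frac{\psi_{j;A}}{h_j}\,\d_x\lambda_j,\qquad j=1,\dots,N,
\end{equation}
and these are flows of the principal hierarchy of the new Frobenius manifold.
\end{theorem}

\begin{proof}
By~\eqref{eq:rauch}, the system~\eqref{eq:whitham} reads $\sum_j(h_j\d_A\lambda_j-\psi_{j;A}\d_x\lambda_j)\psi_j=0$. This is equivalent to~\eqref{eq:diag}, since the $\psi_j$ are independent.

Put $e=\sum\d_j$ and $E=\sum\lambda_j\d_j$. The vector fields $\tilde e=e+\d_\lambda$ and $\tilde E=E+\lambda\d_\lambda$ satisfy $\tilde e\,\xi_j=0$ and $\tilde E\xi_j=\xi_j/2$. Hence their Lie derivatives act on holomorphic families of Prym differentials. They preserve the vanishing of the $\mathfrak a$-periods.

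Let $\omega_{\alpha,p}$ be the Prym differential with principal part $e_\alpha z^p$ and zero $\mathfrak a$-periods, and put $\omega_{\alpha,-1}=0$. Equation~\eqref{eq:Fuchs} gives
\begin{equation*}
\d_\lambda\langle I^{(0)},\chi\rangle=\big\langle I^{(0)},\,\d_\lambda\chi+(\mu-\tfrac12)(\lambda-U)^{-1}\chi\big\rangle.
\end{equation*}
It follows that $\tilde e\,\omega_{\alpha,p}$ has the same principal part as $\omega_{\alpha,p-1}$, and that $\tilde E\omega_{\un,0}$ has principal part $(\mu+\frac12)\un=\frac{1-d}2\un$. By the uniqueness in Theorem~\ref{thm:main},
\begin{equation*}
\tilde e\,\omega_{\alpha,p}=\omega_{\alpha,p-1},\qquad\tilde E\omega_{\un,0}=\tfrac{1-d}2\,\omega_{\un,0}.
\end{equation*}
Evaluating at $\xi_j=0$, we get
\begin{equation}\label{eq:homog}
e\,\psi_{j;\alpha,p}=\psi_{j;\alpha,p-1},\qquad e\,h_j=0,\qquad Eh_j=-\tfrac d2\,h_j.
\end{equation}

The rotation coefficients of our metric are $\d_lh_j/h_l=\gamma_{jl}$. They are symmetric, they are annihilated by $e$, and they satisfy the last equation in~\eqref{eq:rauch}. These are the Darboux--Egoroff equations. Together with the equations for $h_j$ in~\eqref{eq:homog}, they characterize the metrics of Frobenius manifolds with idempotents $\d_j$, Euler vector field $E$ and conformal dimension $d$, see~\cite[Lecture~3]{Dub96}. The characteristic velocities of the principal hierarchy are the ratios $\varphi_{j,p}/h_j$, where $\d_l\varphi_{j,p}=\gamma_{jl}\varphi_{l,p}$, $e\,\varphi_{j,p}=\varphi_{j,p-1}$ and $\varphi_{j,-1}=0$, see~\cite[Lecture~6]{Dub96}. By~\eqref{eq:rauch} and~\eqref{eq:homog}, the functions $\psi_{j;\alpha,p}$ have these properties.
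\end{proof}

\section{The abelian varieties that occur}\label{sec:open}

The theta functions of the classical soliton equations come from special abelian varieties. In this section we show that there is no such restriction for the Dubrovin--Zhang hierarchies taken together.

\begin{theorem}\label{thm:open}
For every $G\geq1$ there is a non-empty open subset of the Siegel half-space of genus $G$ all of whose points occur as the matrix $\Pi^R$ in Theorem~\ref{thm:main}, for Frobenius manifolds of dimension $G$.
\end{theorem}

\begin{proof}
Take $s=G$ and $g_i=1$, and fix distinct numbers $u_i$. A generic skew-symmetric matrix $\mu$ is diagonalizable and has an eigenvector with non-zero components. Such a matrix is the grading operator of a semi-simple Frobenius manifold at a point with canonical coordinates $u_i$, see~\cite[Lecture~3]{Dub96}. Let the $c_{i,j}$ depend holomorphically on the periods $\Pi_{ii}$ of the elliptic curves.

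By~\eqref{eq:P} and~\eqref{eq:Rrec}, we have $P_{i,0;j,0}=-\mu_{ij}/(u_i-u_j)$ for $i\neq j$. Write $K_{i;i,0}=\sigma^{1/2}\rho_i$. Then $\rho_i\neq0$, since a holomorphic differential on an elliptic curve has no zeros. Formula~\eqref{eq:deformed} gives
\begin{equation*}
\Pi^R_{ii}=\Pi_{ii}+O(\sigma),\qquad\sigma^{-1}\Pi^R_{ij}=-2\pi\ii\,\frac{\rho_i\rho_j\,\mu_{ij}}{u_i-u_j}+O(\sigma),\quad i<j.
\end{equation*}
Our estimates are locally uniform in $\mu$, so the left hand sides are holomorphic in $\sigma$, $\Pi_{ii}$ and $\mu_{ij}$. At $\sigma=0$ their Jacobian with respect to the variables $\Pi_{ii}$ and $\mu_{ij}$ is triangular and non-zero. It remains non-zero for small $\sigma\neq0$, and the theorem follows.
\end{proof}

The Jacobians form a family of dimension $3G-3$, and the Prym varieties of unramified double coverings a family of dimension at most $3G$. For $G\geq6$ both numbers are smaller than $G(G+1)/2$. Thus the Dubrovin--Zhang hierarchies have theta-function solutions that belong to neither class.

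\end{document}
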